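\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ue}{\mathbf{e}}
\newcommand{\ux}{\mathbf{x}}
\newcommand{\et}{\quad\text{and}\quad}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\dE}{{\rightarrow}}
\newcommand{\dN}{{\uparrow}}
\newcommand{\dW}{{\leftarrow}}
\newcommand{\dS}{{\downarrow}}

\begin{document}

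\title[Bounded orbits over the Eisenstein integers]
{The $p$-adic Cassels--Swinnerton-Dyer problem over the Eisenstein integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each prime $\varpi$ of the ring of Eisenstein integers, we construct
bounded non-closed orbits of the full diagonal group on the space of
$\{\infty,\varpi\}$-adic lattices of rank two. The construction also gives
non-homogeneous ergodic measures and infinitely many compact orbits inside one
compact set. It rests on an aperiodic coloring of the square lattice.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

In 1955, Cassels and Swinnerton-Dyer \cite{CS} asked whether a product of three
independent real linear forms in three variables which stays away from zero on
$\bZ^3\setminus\{0\}$ must be a multiple of a rational form. They showed that
this would imply Littlewood's conjecture. In dynamical terms, the question is
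whether the bounded orbits of the diagonal group on $\SL_3(\bR)/\SL_3(\bZ)$ are
all compact. It now belongs to a family of conjectures on diagonal actions of
rank at least two, due to Katok and Spatzier \cite{KS} and to Margulis
\cite{Mar} (see the survey \cite{Li}). Barring algebraic obstructions, one
expects that bounded orbits are compact, that ergodic invariant probability
measures are homogeneous, and that a compact set contains only finitely many
compact orbits (see \cite{ELMV} for the last point). The measures of positive
entropy are well understood \cite{EKL,EL}.

The same questions arise for binary forms if one uses two places of a number
field, one archimedean and one finite. Over $\bQ$, this is the setting in which
Einsiedler and Kleinbock \cite{EK} study the $p$-adic Littlewood conjecture of
de Mathan and Teuli\'e \cite{MT}. The only other number fields with a single
archimedean place are the imaginary quadratic fields. We show that all three
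expectations fail over $\bQ(\sqrt{-3})$, at every finite place.

Let $\omega\in\bC$ be a primitive cube root of unity, let $K=\bQ(\omega)$, and
let $\varpi$ be a prime element of $\bZ[\omega]$. Put
$R=\bZ[\omega][1/\varpi]$. We denote by $|\ |_\infty$ the usual absolute value
on $K_\infty=\bC$, and by $|\ |_\varpi$ the absolute value on the completion
$K_\varpi$ for which $|\varpi|_\varpi=|\varpi|_\infty^{-1}$. Thus
\begin{equation}
 \label{eq:product}
 |x|_\infty|x|_\varpi\ge 1 \quad (x\in R\setminus\{0\}),
\end{equation}
with equality when $x$ is a unit of $R$. Define
\[
 G=\PGL_2(\bC)\times\PGL_2(K_\varpi),\qquad
 \Gamma=\PGL_2(R),\qquad X=G/\Gamma,
\]
where $\PGL_2(K)$ is embedded diagonally in $G$. The group $\Gamma$ is an
irreducible non-uniform lattice in $G$. Let
$A\simeq\bC^\times\times K_\varpi^\times$ be the full diagonal subgroup of $G$.

\begin{theoremA}
There exist non-empty compact $A$-invariant subsets $Z\subset Z'$ of $X$ such
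that
\begin{itemize}
\item[(i)] $Z$ contains no closed orbit of any closed subgroup of $G$
  containing $A$,
\item[(ii)] $Z'$ contains infinitely many compact orbits of $A$.
\end{itemize}
In particular, the $A$-orbit of each point of $Z$ is bounded but not closed.
Moreover, $Z$ carries $A$-invariant ergodic probability measures, and none of
them is homogeneous.
\end{theoremA}

Here, a measure is called \emph{homogeneous} if it is the $L$-invariant
probability measure on a closed orbit of some closed subgroup $L$ of $G$. In
terms of linear forms, we obtain the following statement.

\begin{theoremB}
There are uncountably many quadruples
$(\xi,\xi',\eta,\eta')\in\bC^2\times K_\varpi^2$ with $\xi\neq\xi'$ and
$\eta\neq\eta'$ for which
\[
 \inf_{(x,y)\in R^2\setminus\{0\}}
 |(x-\xi y)(x-\xi'y)|_\infty\,|(x-\eta y)(x-\eta'y)|_\varpi>0 .
\]
\end{theoremB}

The classical examples are those where $\xi,\xi'$ and $\eta,\eta'$ are the roots
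in $\bC$ and in $K_\varpi$ of the same irreducible quadratic polynomial of
$K[x]$. They form a countable set.

The main case of both theorems is that of a prime $\varpi$ above a rational
prime $p\equiv1 \bmod 3$, so that $K_\varpi=\bQ_p$. For the other primes, the
ring $R$ is stable under complex conjugation, and quaternion algebras over $\bQ$
already supply compact orbits of $\PGL_2(\bR)\times\PGL_2(\bQ_p)$ in $X$, hence
bounded non-closed orbits of $A$ (compare with \cite{Hin}). That device is not
available when $p$ splits, and it does not account for property (i).

Several non-homogeneous orbit closures are known in characteristic zero. The
example of Rees (see \cite[\S5]{LW}) comes from a factor of rank one.
Maucourant \cite{Mau} uses non-maximal diagonal groups, while the orbits found
by Shapira \cite{Sh} and Tomanov \cite{To} are unbounded. Very recently, Wang
and Wei \cite{WW} obtained bounded examples for the full diagonal group of
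$\mathrm{Sp}_{2m}(\bR)$, starting from bounded geodesics of the modular
surface. To our knowledge, no example in the literature in characteristic zero
gives an invariant measure or a compact invariant set as in Theorem~A, other
than through a factor of rank one. The closest earlier work is in positive
characteristic. There, Adiceam, Nesharim and Lunnon \cite{ANL} disproved the
$t$-adic Littlewood conjecture in characteristic $3$ by means of a substitution
tiling of the plane, Lai and Sprang \cite{LS} extended the result to all odd
characteristics, and Huang and Shi \cite{HS} obtained a bounded non-closed
orbit of a full diagonal group.

Our proof also uses a substitution, described in Section \ref{sec:colorings}. In
Section \ref{sec:matrices}, we turn its colorings into arrays of matrices over
$K$ depending on a parameter $T$. The coding of diagonal orbits by plane tilings
goes back to Mozes \cite{Mo}, and the matrix identity that we need is a form of
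the zero curvature representation of Hirota's discrete sine-Gordon equation
\cite{Hir,BS}. In Section \ref{sec:orbits}, we take for $T$ a large power of
$\varpi$ and obtain bounded orbits. The two theorems are proved in Sections
\ref{sec:forms} and \ref{sec:closed}. The construction depends on the cube roots
of unity. It does not settle the corresponding problem over $\bZ[1/p]$, nor the
original question on ternary forms, nor the $p$-adic Littlewood conjecture.

\section{Colorings of the square lattice}
\label{sec:colorings}

\subsection{Admissible colorings}

A \emph{coloring} is a map $c\colon\bZ^2\to\{-1,0,1\}$. We view $c(m,n)$ as the
color of the square $[m,m+1]\times[n,n+1]$. A vertex $(m,n)$ is called
\emph{even} or \emph{odd} according to the parity of $m+n$. The colors around it
are, counterclockwise from the north-east,
\[
 c_1=c(m,n),\ \ c_2=c(m-1,n),\ \ c_3=c(m-1,n-1),\ \ c_4=c(m,n-1).
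\]
We say that $c$ is \emph{admissible} if
\begin{itemize}
\item[(C1)] $c_1+c_2+c_3+c_4=0$ in $\bZ$ at each even vertex,
\item[(C2)] $c_1+c_3\equiv c_2+c_4 \bmod 3$ at each odd vertex.
\end{itemize}
In both cases, three of the four colors determine the last one. So an admissible
coloring is determined by its values $c(m,0)$ and $c(0,n)$ with $m,n\in\bZ$.

The admissible colorings form a compact space $\Omega$ for the product topology,
and this space contains the zero coloring. The group $2\bZ^2$ acts on $\Omega$
by the shifts $(\sigma_vc)(u)=c(u+v)$. We say that $c$ is \emph{periodic} if its
orbit under this action is finite.

\subsection{A substitution}

We identify $\{-1,0,1\}$ with $\bZ/3\bZ$. For each color $j$, let $B_j(a,b)$
$(0\le a,b\le2)$ be the color of the square $[a,a+1]\times[b,b+1]$ in Figure
\ref{fig:block}. Let $\varphi\colon\bZ\to\{0,1,2\}$ be the map of period $6$
whose values at $0,\dots,5$ are $0,1,2,2,1,0$. For a coloring $c$, we define
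\[
 (Sc)(m,n)=B_j(\varphi(m),\varphi(n))
 \quad\text{where}\quad
 j=c(\lfloor m/3\rfloor,\lfloor n/3\rfloor).
\]
Thus each square of color $j$ is replaced by a copy of $B_j$, and adjacent
copies are oriented as mirror images of each other. These reflections respect
the parity of the vertices.

\begin{figure}[h]
\begin{tikzpicture}[scale=1.6]
 \draw (0,0) grid (3,3);
 \node at (0.5,0.5) {$j$};
 \node at (1.5,0.5) {$j+1$};
 \node at (2.5,0.5) {$-j-1$};
 \node at (0.5,1.5) {$j-1$};
 \node at (1.5,1.5) {$0$};
 \node at (2.5,1.5) {$j+1$};
 \node at (0.5,2.5) {$1-j$};
 \node at (1.5,2.5) {$j-1$};
 \node at (2.5,2.5) {$j$};
 \foreach \x/\y in {0/0,2/0,1/1,3/1,0/2,2/2,1/3,3/3}
   \fill (\x,\y) circle (1.6pt);
 \node[below left] at (0,0) {$(0,0)$};
 \node[above right] at (3,3) {$(3,3)$};
\end{tikzpicture}
\caption{The block $B_j$, with entries modulo $3$. The even vertices are marked.}
\label{fig:block}
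\end{figure}

The map $S$ is continuous, it is injective because $B_j(0,0)=j$, and it
satisfies $S\sigma_v=\sigma_{3v}S$ for each $v\in2\bZ^2$.

\begin{lemma}
\label{lemma:substitution}
If $c$ is admissible, then so is $Sc$.
\end{lemma}

\begin{proof}
Consider first the four interior vertices of a block. At $(1,1)$ and at $(2,2)$,
the colors are $j-1$, $j$, $j+1$ and $0$. As integers, they are $-1,0,1,0$ in
some order, so (C1) holds. At $(2,1)$ and at $(1,2)$, condition (C2) reads
$2(j+1)\equiv-j-1$ and $2(j-1)\equiv1-j$, both true modulo $3$.

Consider next a vertex in the interior of a side shared by two blocks. If it is
even, then the two squares of either block that touch it have opposite colors,
so (C1) holds. If it is odd, then the difference of these two colors does not
depend on $j$ modulo $3$. By the mirror symmetry, it is the same for both
blocks, which gives (C2).

Finally, the four blocks that meet at a vertex $3v$ all present the same corner
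to it. If $v$ is even, the colors of $Sc$ around $3v$ are those of $c$ around
$v$. If $v$ is odd, they are their images under one of the maps $j\mapsto-j-1$
or $j\mapsto1-j$, and these maps preserve (C2).
\end{proof}

\subsection{An aperiodic set of colorings}

For each integer $r\ge0$, let $Y_r$ be the union of the sets
$\sigma_vS^r(\Omega)$ with $v\in2\bZ^2$. As $v$ only matters modulo
$2\cdot3^r$, this is a non-empty compact shift-invariant subset of $\Omega$.
Since $Y_{r+1}\subset Y_r$, the same is true of
\[
 Y=\bigcap_{r\ge0}Y_r .
\]

\begin{lemma}
\label{lemma:Y}
The set $Y$ contains no periodic coloring, it is uncountable, and it contains a
limit of periodic elements of $\Omega$.
\end{lemma}

\begin{proof}
For any $c\in\Omega$, we have, modulo $3$,
\[
 (Sc)(m,0)-(Sc)(m-1,0)\equiv
 \begin{cases}
  1 &\text{if $m\equiv1 \bmod 6$,}\\
  -1 &\text{if $m\equiv5 \bmod 6$.}
 \end{cases}
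\]
So, if $Sc$ is fixed by $\sigma_{(2q,0)}$, then $3$ divides $q$, and the
injectivity of $S$ shows that $c$ is fixed by $\sigma_{(2q/3,0)}$. By induction,
an element of $Y_r$ can be fixed by $\sigma_{(2q,0)}$ only if $3^r$ divides $q$.
This proves the first assertion.

A minimal non-empty closed invariant subset of $Y$ has no isolated point, since
otherwise it would be discrete and thus finite. It is therefore uncountable.
Finally, the colorings $S^r(0)$ are periodic and each of their accumulation
points lies in $Y$.
\end{proof}

\section{From colorings to matrices}
\label{sec:matrices}

In this section, we fix $c\in\Omega$ and $T=\varpi^N$, where $N$ is a positive
multiple of $3$. Then
\begin{equation}
 \label{eq:T}
 T\in R^\times \et T\equiv1 \bmod 2R,
\end{equation}
because $R/2R$ is either zero or the field with four elements. Unless they are
applied to vectors or modules, matrices stand for their classes in $\PGL_2$.
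They act on the projective line by M\"obius transformations.

\subsection{Some identities}

Let $\mu_6\subset R^\times$ be the group of sixth roots of unity. For
$a\in\mu_6$ and any non-zero scalar $x$, put
\[
 \rho(a)=\mat{1}{a}{-a}{1},\quad D(x)=\mat{x}{0}{0}{1},\quad
 H=\mat{1}{T}{0}{1},\quad V=\mat{T}{-1}{0}{1}.
\]
The elements $\rho(a)$ are distinct and commute. They satisfy
$\rho(-a)=\rho(a)^{-1}$ and $\rho(a)\rho(1/a)=\rho(1)^2$. Upon setting
$\kappa=\rho(\omega)\rho(1)^{-1}$, this gives
\begin{equation}
 \label{eq:kappa}
 \rho(\epsilon\omega^j)=\big(\rho(1)\kappa^j\big)^\epsilon
 \quad (\epsilon=\pm1,\ j\in\{-1,0,1\}).
\end{equation}

\begin{lemma}
\label{lemma:identity}
For $x\in\mu_6$, put $M(x)=\rho(1/x)V^{-1}D(x)H$. Then $M(x)M(1/x)=1$ in
$\PGL_2(K)$.
\end{lemma}

\begin{proof}
With $b=1+(x+1/x)T$, we find
\[
 M(x)=\mat{1}{1/x}{-1/x}{1}\mat{x}{xT+1}{0}{T}=\mat{x}{b}{-1}{-1/x}.
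\]
Replacing $x$ by $1/x$ turns the last matrix into the opposite of its adjugate.
\end{proof}

To the square $[m,m+1]\times[n,n+1]$, we attach the \emph{weight}
\[
 w(m,n)=(-1)^{m+n}\,\omega^{(-1)^mc(m,n)}\in\mu_6 .
\]
We number the weights $w_1,\dots,w_4$ around a vertex in the same way as the
colors. Since $-w_1w_2$ and $-w_1/w_4$ are cube roots of unity, we have
\begin{equation}
 \label{eq:nondeg}
 w_1w_2\neq1 \et w_1\neq w_4 .
\end{equation}

\begin{lemma}
\label{lemma:vertex}
We have $w_1w_2=w_3w_4$ at each odd vertex, and
$\rho(w_1)\rho(w_2)=\rho(w_3)\rho(w_4)$ at each even vertex.
\end{lemma}

\begin{proof}
At the vertex $(m,n)$, we have
\[
 w_1w_2=-\omega^{(-1)^m(c_1-c_2)} \et w_3w_4=-\omega^{(-1)^m(c_4-c_3)},
\]
while \eqref{eq:kappa} yields
\[
 \rho(w_1)\rho(w_2)=\kappa^{(-1)^n(c_1+c_2)} \et
 \rho(w_3)\rho(w_4)=\kappa^{-(-1)^n(c_3+c_4)} .
\]
So the two assertions follow respectively from (C2) and (C1).
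\end{proof}

\subsection{The array of matrices}

A \emph{flag} is a pair $(v,e)$ made of a vertex $v$ of the square lattice and
an edge $e$ containing $v$. We denote the four flags at $v$ by $(v,\dE)$,
$(v,\dN)$, $(v,\dW)$ and $(v,\dS)$, according to the direction in which $e$
leaves $v$. If $s$ is a square of weight $w$ and $e$ is a vertical side of $s$,
we put $x(s,e)=w$ when $e$ is the right side, and $x(s,e)=1/w$ when $e$ is the
left side.

\begin{lemma}
\label{lemma:array}
There is a unique map $g$ from the set of flags to $\PGL_2(K)$ with
$g(0,\dE)=1$ which has the following properties.
\begin{itemize}
\item[1)] If an edge $e$ joins an odd vertex $u$ to an even vertex $v$, then
 $g(u,e)^{-1}g(v,e)$ is $H$ when $e$ is horizontal, and $V$ when $e$ is
 vertical.
\item[2)] If a horizontal side $h$ and a vertical side $e$ of a square $s$ meet
 at $v$, then
 \[
  \begin{aligned}
  g(v,e)^{-1}g(v,h)&=D(x(s,e)) &&\text{when $v$ is odd,}\\
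  g(v,h)^{-1}g(v,e)&=\rho(1/x(s,e)) &&\text{when $v$ is even.}
  \end{aligned}
 \]
\end{itemize}
\end{lemma}

\begin{proof}
Join two flags when 1) or 2) prescribes the quotient of their images. The
resulting graph is that of a tiling of the plane, with one octagon for each
square and one quadrilateral for each vertex. As the plane is simply connected,
it suffices to show that the product of the prescribed quotients around each of
these faces is $1$.

The two even corners of a square $s$ are joined by two paths along its boundary,
one through each vertical side $e$. Going from the horizontal flag at the even
end of $e$ to the horizontal flag at the other even corner, we collect
successively $\rho(1/x)$, $V^{-1}$, $D(x)$ and $H$, where $x=x(s,e)$. So the
product around the octagon is $M(x)M(1/x)=1$.

At a vertex $v$, we can go from $(v,\dW)$ to $(v,\dE)$ through $(v,\dN)$ or
through $(v,\dS)$. If $v$ is odd, the two products are $D(w_1w_2)^{-1}$ and
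$D(w_3w_4)^{-1}$. If $v$ is even, they are $\rho(1/w_2)\rho(w_1)^{-1}$ and
$\rho(1/w_3)\rho(w_4)^{-1}$. Since $\rho(1/a)=\rho(1)^2\rho(a)^{-1}$, they agree
in both cases by Lemma \ref{lemma:vertex}.
\end{proof}

For later use, we record the effect of going straight through a vertex $v$:
\begin{equation}
 \label{eq:straight}
 \begin{array}{c|cc}
  & \text{$v$ odd} & \text{$v$ even}\\ \hline
  g(v,\dW)^{-1}g(v,\dE) & D(w_1w_2)^{-1} & \rho(1/w_2)\rho(w_1)^{-1}\\
  g(v,\dS)^{-1}g(v,\dN) & D(w_1/w_4) & \rho(w_1)\rho(w_4)^{-1}
 \end{array}
\end{equation}
Let $\cQ$ be the finite set of all elements
\[
 \rho(a)\rho(b)^{-1}=\mat{1+ab}{a-b}{b-a}{1+ab}
 \quad (a,b\in\mu_6,\ a\neq b).
\]
This set is stable under inversion. Each $Q\in\cQ$ satisfies
$Q(\infty)\neq\infty$ and is determined by $Q(\infty)$. Define also
\[
 E_{\lambda,\theta}(z)=\lambda z+(\lambda-1)\theta,
\]
so that $H^{-1}D(\lambda)H=E_{\lambda,T}$ and
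$V^{-1}D(\lambda)V=E_{\lambda,-1/T}$. Put $\ue_1=(1,0)$ and $\ue_2=(0,1)$. By
\eqref{eq:nondeg} and \eqref{eq:straight}, we have, for each $v\in2\bZ^2$,
\begin{equation}
 \label{eq:steps}
 \begin{aligned}
 g(v,\dE)^{-1}g(v+2\ue_1,\dE)&=E_{\lambda,T}\,Q,\\
 g(v,\dN)^{-1}g(v+2\ue_2,\dN)&=E_{\lambda',-1/T}\,Q',\\
 g(v,\dE)^{-1}g(v,\dN)&=\rho(w(v)),
 \end{aligned}
\end{equation}
with $\lambda,\lambda'\in\mu_6\setminus\{1\}$ and $Q,Q'\in\cQ$. Here
$D(\lambda)$ and $Q$ are given by the first row of \eqref{eq:straight} at the
vertices $v+\ue_1$ and $v+2\ue_1$, while $D(\lambda')$ and $Q'$ are given by its
second row at $v+\ue_2$ and $v+2\ue_2$.

\subsection{Integrality}

The values of $g$ need not belong to $\Gamma$, but they come close to it. Define
two points of $X$ by $o_0=\Gamma$ and $o_1=\rho(1)\Gamma$.

\begin{lemma}
\label{lemma:integral}
For each flag $(v,e)$ with $v$ even, the element $g(v,e)$ preserves the set
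$\{o_0,o_1\}$.
\end{lemma}

\begin{proof}
For $\gamma\in\GL_2(K)$, the coset $\gamma\Gamma$ is determined by the class of
the module $\gamma R^2$ under multiplication by $K^\times$. The points $o_0$ and
$o_1$ correspond in this way to
\[
 \Lambda_0=R^2 \et
 \Lambda_1=\rho(1)R^2=\{(x,y)\in R^2\,;\,x\equiv y \bmod 2R\}.
\]
By construction, $g(v,e)$ is a product of elements $\rho(a)$ and
$W_1^{-1}D(a)W_2$ with $a\in\mu_6$ and $W_1,W_2\in\{H,V\}$. We examine these
factors in turn.

Since $\rho(1)\Lambda_1=2\Lambda_0$, the elements $\rho(\pm1)$ exchange $o_0$
and $o_1$. If $a\neq\pm1$, then $1+a^2$ is a unit. So the matrix $\rho(a)$
preserves $\Lambda_0$, and it preserves $\Lambda_1$ because it commutes with the
matrix $\rho(1)$. Finally, by \eqref{eq:T}, both $H$ and $V$ belong to
$\GL_2(R)$ and map $\Lambda_1$ onto $2R\times R$. As $D(a)$ preserves $R^2$ and
$2R\times R$, the matrix $W_1^{-1}D(a)W_2$ preserves $\Lambda_0$ and
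$\Lambda_1$.
\end{proof}

\section{Construction of bounded orbits}
\label{sec:orbits}

\subsection{Diagonalization along a line}

The next lemma will be applied to the rows of the array at the place $\infty$,
and to its columns at the place $\varpi$.

\begin{lemma}
\label{lemma:line}
Let $k$ be $\bC$ or $K_\varpi$, with its absolute value $|\ |$. There are a
constant $C>0$ and a compact set $\cF_k\subset\PGL_2(k)$ with the following
property. Let $\theta\in k$ with $|\theta|\ge C$. To each sequence
$(\lambda_m,Q_m)_{m\in\bZ}$ in $(\mu_6\setminus\{1\})\times\cQ$, one can attach
elements $F_m\in\cF_k$ and $\alpha_m\in k^\times$ so that
\begin{itemize}
\item[(i)] $E_{\lambda_m,\theta}\,Q_mF_{m+1}=F_mD(\alpha_m)$ and
 $\big|\log|\alpha_m|-2\log|\theta|\big|\le C$ for each $m$,
\item[(ii)] $F_0$ is a continuous function of the sequence, and $F_m$ is the
 value of this function on the sequence shifted by $m$,
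\item[(iii)] the points $F_0(\infty)$ and $F_0(0)$ determine the sequence.
\end{itemize}
\end{lemma}

\begin{proof}
All implied constants below depend only on $k$, and $|\theta|$ is assumed to be
large. Each $Q\in\cQ$ has the form
\begin{equation}
 \label{eq:Q}
 Q(z)=Q(\infty)+\frac{\beta_Q}{z-\delta_Q}
 \quad\text{with $\beta_Q\neq0$.}
\end{equation}
So there is a number $b>0$ such that each $Q\in\cQ$ maps the set
$U=\{z\in k\,;\,|z|\ge2b\}$ into the disk $B=\{z\in k\,;\,|z|\le b\}$ and is
$(1/2)$-Lipschitz on $U$. The map $E_m=E_{\lambda_m,\theta}$ and its inverse
$E_{1/\lambda_m,\theta}$ are isometries of $k$ with
$|E_m^{\pm1}(z)|\asymp|\theta|$ for $z\in B$. In particular, they send $B$ into
$U$. Thus $Q_{m-1}E_m$ and $Q_m^{-1}E_m^{-1}$ are $(1/2)$-Lipschitz maps from
$B$ to itself, and there are unique sequences $(y_m)_{m\in\bZ}$ and
$(\xi'_m)_{m\in\bZ}$ in $B$ with
\[
 y_m=Q_{m-1}E_m(y_{m+1}) \et \xi'_{m+1}=Q_m^{-1}E_m^{-1}(\xi'_m).
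\]
Their terms depend continuously on the given sequence. Put
\[
 \xi_m=E_m(y_{m+1})\in U \et F_m=\mat{1}{\xi'_m}{1/\xi_m}{1}.
\]
Then (ii) holds. The entries of this matrix are bounded and its determinant
$d_m=1-\xi'_m/\xi_m$ satisfies $1/2\le|d_m|\le3/2$, so $F_m$ lies in a compact
set depending only on $k$.

We have $F_m(\infty)=\xi_m$ and $F_m(0)=\xi'_m$. Since $Q_m(\xi_{m+1})=y_{m+1}$,
the map $E_mQ_m$ sends $\xi_{m+1}$ to $\xi_m$. It also sends $\xi'_{m+1}$ to
$\xi'_m$. Hence $F_m^{-1}E_mQ_mF_{m+1}=D(\alpha_m)$ for some
$\alpha_m\in k^\times$. Taking derivatives at $0$ and applying \eqref{eq:Q} to
$Q=Q_m^{-1}$, we get
\[
 |\alpha_m|=\frac{|d_{m+1}|}{|d_m|}\cdot
 \frac{|E_m^{-1}(\xi'_m)-\delta_Q|^2}{|\beta_Q|}\asymp|\theta|^2,
\]
which proves (i). Finally, the estimates
\[
 \xi_m=(\lambda_m-1)\theta+O(1) \et
 E_m^{-1}(\xi_m)=Q_m(\infty)+O(1/|\theta|)
\]
show that $\xi_m$ determines $\lambda_m$, then $Q_m$, and so $\xi_{m+1}$.
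Similarly, the estimates
\[
 \xi'_{m+1}=Q_m^{-1}(\infty)+O(1/|\theta|) \et
 Q_m(\xi'_{m+1})=(1/\lambda_m-1)\theta+O(1)
\]
show that $\xi'_{m+1}$ determines $Q_m$, then $\lambda_m$, and so $\xi'_m$. This
yields (iii).
\end{proof}

\subsection{Diagonalization in the plane}

Let $c\in\Omega$, and let $N$ be large. We put
\[
 t=2\log|T|_\infty=2\log|1/T|_\varpi
 \et g_v=g(v,\dE) \quad (v\in2\bZ^2).
\]
By \eqref{eq:steps}, Lemma \ref{lemma:line} applies to each row of $2\bZ^2$ with
$k=\bC$ and $\theta=T$, and attaches an element $F_v^\infty\in\PGL_2(\bC)$ to
each $v\in2\bZ^2$. It also applies to each column with $k=K_\varpi$ and
$\theta=-1/T$, and gives elements $F_v^\varpi\in\PGL_2(K_\varpi)$. We set
\[
 F_v=F_v(c)=\big(F_v^\infty,\ \rho(w(v))F_v^\varpi\big)\in G .
\]
These elements lie in a compact set $\cF\subset G$ which does not depend on $c$
or $N$. The map $F_0\colon\Omega\to G$ is continuous, and
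$F_v(c)=F_0(\sigma_vc)$.

We measure the elements of $A$ through the proper homomorphism
\[
 \ell\colon A\to\bR^2,\qquad
 \ell(D(\alpha),D(\beta))=(\log|\alpha|_\infty,\log|\beta|_\varpi),
\]
and we write $\|(s_1,s_2)\|_1=|s_1|+|s_2|$.

\begin{lemma}
\label{lemma:plane}
There is a constant $C_1$, independent of $c$ and $N$, such that, for $N$ large
enough, the elements $a_v=F_0^{-1}g_vF_v$ belong to $A$ and satisfy
\[
 \|\ell(a_{v+2\ue_i})-\ell(a_v)-t\ue_i\|_1\le C_1
 \quad (v\in2\bZ^2,\ i=1,2).
\]
\end{lemma}

\begin{proof}
Consider first the components in $\PGL_2(\bC)$. By Lemma \ref{lemma:line} (i),
that of $a_v^{-1}a_{v+2\ue_1}$ is $D(\alpha)$ with
$\big|\log|\alpha|_\infty-t\big|\le C$. We may assume that $t>C$. Fix $n\in\bZ$
and let $P_m$ be the component of $a_v^{-1}a_{v+2\ue_2}$ for $v=(2m,2n)$. Since
$|1/T|_\infty\le1$, the formulas \eqref{eq:steps} show that $P_m$ lies in a
compact subset of $\PGL_2(\bC)$ which is independent of $v$, $c$ and $N$. On the
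other hand, we have
\[
 P_m=D(\pi_m)^{-1}P_0D(\pi'_m)
\]
for complex numbers $\pi_m$ and $\pi'_m$ which tend to $\infty$ as
$m\to+\infty$ and to $0$ as $m\to-\infty$. For $P=(p_{ij})$, the quotients
$p_{21}^2/\det P$ and $p_{12}^2/\det P$ are continuous functions on
$\PGL_2(\bC)$. Going from $P_0$ to $P_m$ multiplies the first by $\pi_m\pi'_m$
and divides the second by that number. As both remain bounded, they vanish. So
each $P_m$ is diagonal, and equal to $D(\alpha)$ with $\log|\alpha|_\infty$
uniformly bounded.

The same argument applies to the components in $\PGL_2(K_\varpi)$ with rows and
columns exchanged, since $|T|_\varpi\le1$. As $a_0=1$, the conclusion follows.
\end{proof}

From now on, we fix $N$ so large that the above holds and that $t\ge C_1+1$. We
denote by $A_0$ the compact set $\ell^{-1}([-t,t]^2)$.

\begin{lemma}
\label{lemma:cover}
For each $c\in\Omega$, the sets $A_0a_v^{-1}$ with $v\in2\bZ^2$ cover $A$.
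\end{lemma}

\begin{proof}
Let $a\in A$ and $v\in2\bZ^2$. If the $i$-th coordinate of $\ell(aa_v)$ has
absolute value greater than $t$, then replacing $v$ by one of $v\pm2\ue_i$
decreases $\|\ell(aa_v)\|_1$ by at least $t-C_1\ge1$. After finitely many such
steps, we have $aa_v\in A_0$.
\end{proof}

\subsection{The orbits attached to a coloring}

For $c\in\Omega$, we define
\[
 x_i(c)=F_0(c)^{-1}o_i\in X \quad (i=0,1).
\]
Since $a_v^{-1}F_0^{-1}=F_v^{-1}g_v^{-1}$, Lemma \ref{lemma:integral} gives
\begin{equation}
 \label{eq:shift}
 a_v^{-1}\{x_0(c),x_1(c)\}=\{x_0(\sigma_vc),x_1(\sigma_vc)\}
 \quad (v\in2\bZ^2).
\end{equation}
We also need to know that the coloring can essentially be recovered from
$F_0(c)$.

\begin{lemma}
\label{lemma:fibers}
The map $c\mapsto F_0(c)A$ from $\Omega$ to $G/A$ is at most three-to-one.
\end{lemma}

\begin{proof}
Suppose that the coset $F_0(c)A$ and the color $c(0,0)$ are given. Then we know
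the images of $0$ and $\infty$ under $F_0^\infty$ and under $F_0^\varpi$. By
Lemma \ref{lemma:line} (iii), we therefore know the first row of
\eqref{eq:straight} at each vertex $(m,0)$, and its second row at each vertex
$(0,n)$. The former determines either of $w(m,0)$ and $w(m-1,0)$ in terms of the
other, and the latter does the same for $w(0,n)$ and $w(0,n-1)$. So all the
colors $c(m,0)$ and $c(0,n)$ are known, and they determine $c$.
\end{proof}

\begin{theorem}
\label{thm:coding}
Let $\Sigma$ be a closed shift-invariant subset of $\Omega$. Then
\[
 Z(\Sigma)=\bigcup_{c\in\Sigma}\big(Ax_0(c)\cup Ax_1(c)\big)
\]
is a compact subset of $X$. Moreover, for $c\in\Omega$ and $i\in\{0,1\}$, the
orbit $Ax_i(c)$ is closed if and only if $c$ is periodic.
\end{theorem}

\begin{proof}
By Lemma \ref{lemma:cover} and \eqref{eq:shift}, we have
$Z(\Sigma)=A_0x_0(\Sigma)\cup A_0x_1(\Sigma)$. This set is compact because $x_0$
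and $x_1$ are continuous.

Suppose that $c$ is periodic, and let $\Pi$ be its stabilizer in $2\bZ^2$. By
Lemmas \ref{lemma:plane} and \ref{lemma:cover}, the translates of a suitable
compact set by the elements $a_v^{-1}$ with $v\in\Pi$ cover $A$. By
\eqref{eq:shift}, these elements preserve $\{x_0(c),x_1(c)\}$. So the stabilizer
of that set is cocompact in $A$, and so is the stabilizer of $x_i(c)$. Thus
$Ax_i(c)$ is compact.

Conversely, suppose that $Ax_i(c)$ is closed. Then it is compact, so it is equal
to $A_1h\Gamma/\Gamma$ for some $h\in G$ and some compact set $A_1\subset A$. By
\eqref{eq:shift}, for each $v\in2\bZ^2$, we can write
\[
 F_v^{-1}\rho(1)^j=ah\gamma
 \quad\text{with}\quad j\in\{0,1\},\ a\in A_1,\ \gamma\in\Gamma .
\]
Since $F_v\in\cF$ and $\Gamma$ is discrete, there are only finitely many
possibilities for $\gamma$. Hence the cosets
$F_0(\sigma_vc)A=\rho(1)^j\gamma^{-1}h^{-1}A$ are finite in number. By Lemma
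\ref{lemma:fibers}, the orbit of $c$ is finite.
\end{proof}

\section{Products of linear forms}
\label{sec:forms}

We use the following version of the easy half of Mahler's compactness
criterion.

\begin{lemma}
\label{lemma:Mahler}
Let $h_\infty\in\GL_2(\bC)$ and $h_\varpi\in\GL_2(K_\varpi)$ represent an
element $h$ of $G$ such that the $A$-orbit of $h\Gamma$ is bounded. For
$\nu\in\{\infty,\varpi\}$, let $L_{\nu,1}$ and $L_{\nu,2}$ be the linear forms
given by the rows of $h_\nu$. Then
\[
 \inf_{\ux\in R^2\setminus\{0\}}\ \prod_{\nu}
 |L_{\nu,1}(\ux)L_{\nu,2}(\ux)|_\nu>0 .
\]
\end{lemma}

\begin{proof}
For $f\in G$ and $\ux\in R^2\setminus\{0\}$, put
\[
 \Delta(f,\ux)=\prod_\nu\frac{\|f_\nu\ux\|_\nu^2}{|\det f_\nu|_\nu},
\]
where $\|\ \|_\nu$ is the maximum norm. This does not depend on the matrices
$f_\nu$ chosen to represent $f$. By \eqref{eq:product}, we have
$\Delta(1,\ux)\ge1$ and $\Delta(f\gamma,\ux)=\Delta(f,\gamma\ux)$ for each
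$\gamma\in\GL_2(R)$. It follows that $\Delta(f,\ux)$ has a positive lower bound
when $f\Gamma$ stays in a compact subset of $X$. So there is $\epsilon>0$ with
$\Delta(ah,\ux)\ge\epsilon$ for all $a\in A$ and all $\ux\neq0$. When $a$ has
components $D(\alpha_\nu)$, this reads
\[
 \prod_\nu\max\big\{|\alpha_\nu|_\nu|L_{\nu,1}(\ux)|_\nu^2,\
 |\alpha_\nu|_\nu^{-1}|L_{\nu,2}(\ux)|_\nu^2\big\}\ge\epsilon .
\]
Therefore none of the four forms vanishes at $\ux$, and we conclude by choosing
$\alpha_\nu=L_{\nu,2}(\ux)/L_{\nu,1}(\ux)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $c\in Y$. Denote by $\xi,\xi'$ the images of $\infty,0$ under the complex
component of $F_0(c)$, and by $\eta,\eta'$ their images under its $\varpi$-adic
component. By Theorem \ref{thm:coding}, the preceding lemma applies to
$h=F_0(c)^{-1}$. The zeros of the four linear forms on the projective line are
$\xi,\xi',\eta,\eta'$. None of them is $\infty$, since the forms do not vanish
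at $(1,0)$. So the forms are non-zero multiples of $x-\xi y$, $x-\xi'y$,
$x-\eta y$ and $x-\eta'y$, and the quadruple has the required property. As it
determines the coset $F_0(c)A$, Lemmas \ref{lemma:Y} and \ref{lemma:fibers} show
that uncountably many quadruples arise in this way.
\end{proof}

\begin{corollary}
\label{cor:pairs}
There are uncountably many pairs $(\xi,\eta)\in\bC\times K_\varpi$ for which
\[
 \inf_{(x,y)\in\bZ[\omega]^2\setminus\{0\}}
 \max\{|x|_\infty,|y|_\infty\}\,|x-\xi y|_\infty\,|x-\eta y|_\varpi>0 .
\]
\end{corollary}

\begin{proof}
Let $(\xi,\xi',\eta,\eta')$ be as in Theorem B. For $x,y\in\bZ[\omega]$, we have
$|x-\xi'y|_\infty\ll\max\{|x|_\infty,|y|_\infty\}$ and
$|x-\eta'y|_\varpi\ll1$. So $(\xi,\eta)$ has the stated property, and by
symmetry so does $(\xi',\eta')$. These two pairs cannot both range over
countable sets.
\end{proof}

\begin{remark}
A counterexample to the $\varpi$-adic Littlewood conjecture would require an
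inequality of this type with $|x-\eta y|_\varpi$ replaced by $|y|_\varpi$, that
is with $\eta=\infty$. As seen above, this value of $\eta$ never occurs for a
bounded orbit of the whole group $A$.
\end{remark}

\section{Closed orbits and invariant measures}
\label{sec:closed}

It remains to exclude the orbits of groups larger than $A$.

\begin{lemma}
\label{lemma:overgroups}
Let $L$ be a closed subgroup of $G$ containing $A$, and let $x\in X$. If $Lx$ is
compact, then $Ax$ is compact.
\end{lemma}

\begin{proof}
Suppose that some $f\in L$ does not normalize $A$. Then, for $k=\bC$ or
$k=K_\varpi$, its component in $\PGL_2(k)$ does not normalize the diagonal
subgroup $A_k$ of that factor. The group $L_k=L\cap\PGL_2(k)$ is closed, so it
is a real or $p$-adic Lie subgroup. It contains $A_k$ and $fA_kf^{-1}$. Hence
its Lie algebra contains the diagonal subalgebra strictly, and thus contains a
non-zero element with zero diagonal. Conjugation by $D(\alpha)$ multiplies the
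two other entries by $\alpha$ and $1/\alpha$. Using $\alpha=2$ to separate them
and then letting $\alpha$ run through $k^\times$, we see that this Lie algebra
contains one of the two root spaces. So $L_k$ contains a neighborhood of $1$ in
the corresponding unipotent group $U_k$ and, by conjugation, the whole of $U_k$.

Write $x=h\Gamma$. For a suitable $u\in U_k$, one of the two coordinates of the
image of $(1,0)$ under the $k$-component of $uh$ is zero. By Lemma
\ref{lemma:Mahler}, the orbit $Aux$ is then unbounded, although it is contained
in $Lx$.

This contradiction shows that $L$ normalizes $A$. So $A$ has index at most $4$
in $L$ and is open in $L$. Since the compact orbit $Lx$ is homeomorphic to the
quotient of $L$ by the stabilizer of $x$, the $A$-orbits that it contains are
open in $Lx$, and therefore closed.
\end{proof}

\begin{proof}[Proof of Theorem A]
Put $Z=Z(Y)$ and $Z'=Z(\Omega)$. By Theorem \ref{thm:coding}, these are
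non-empty compact $A$-invariant sets. Since $Y$ contains no periodic coloring,
no $A$-orbit in $Z$ is closed. In view of Lemma \ref{lemma:overgroups}, this
proves (i).

By Lemma \ref{lemma:Y}, there is a sequence of periodic colorings $c_r\in\Omega$
converging to some $c\in Y$. The orbits $Ax_0(c_r)$ are compact and contained in
$Z'$. If they were finite in number, their union would be closed and so would
contain $x_0(c)$. This is impossible because $Ax_0(c)$ is not closed. Thus (ii)
holds.

Finally, as $A$ is abelian and $Z$ is compact, there are $A$-invariant
probability measures on $Z$, and hence ergodic ones. Suppose that such a measure
$\mu$ is homogeneous. Then its stabilizer in $G$ is a closed subgroup containing
$A$ which acts transitively on the support of $\mu$. That support is a closed
subset of $Z$, in contradiction with (i).
\end{proof}

\end{document}
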